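\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\allowdisplaybreaks

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\RT}{\mathbb{R}\times\mathbb{T}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Ic}{\mathcal{I}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Vc}{\mathcal{V}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Xc}{\mathcal{X}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
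\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\newcommand{\norm}[1]{\lVert #1\rVert}

\begin{document}

\title[Generic growth of Sobolev norms for mZK]
{Generic growth of Sobolev norms for the modified Zakharov-Kuznetsov equation on $\RT$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the modified Zakharov-Kuznetsov equation on $\RT$ has global solutions which
are bounded in $H^1$ and unbounded in $H^s$, for every $s\geq\frac32$, and that this
behaviour is generic. The corresponding data form a dense $G_\delta$-subset of $H^s$ in the
defocusing case, and of the set of data below the ground state mass in the focusing case.
The growth is driven by resonant quartets in which exactly three waves travel at the same
speed. We find trees of such quartets from rational points on a family of elliptic curves,
and we move energy along these trees by a control argument for the envelope equations.
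\end{abstract}

\maketitle

\section{Introduction}

Let $\T=\R/2\pi\Z$. The subject of this article is the long-time behaviour of real-valued
solutions $u=u(t,x,y)$ of
\begin{equation}\label{CP}\tag{CP}
\partial_tu+\partial_x\Delta_{xy}u=\pm\partial_x(u^3),\qquad u(t=0)=u_0\in H^s(\RT).
\end{equation}
This is the modified Zakharov-Kuznetsov equation (mZK), the cubic variant of the plasma
model of \cite{ZK}. Its flow preserves the mass and the energy,
\[
\int_{\RT}u^2\,\mathrm{d}(x,y)\qquad\text{and}\qquad
\int_{\RT}\tfrac12|\nabla u|^2\pm\tfrac14u^4\,\mathrm{d}(x,y).
\]
The sign $+$ is called defocusing and the sign $-$ focusing.

We recall what is known. The quadratic equation on the cylinder was studied in
\cite{LPS,MP,CL}, among others. For \eqref{CP}, Farah and Molinet \cite{FM} proved local
well-posedness for $s>\frac56$. They also showed that $H^1$-solutions are global and bounded
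in $H^1$, for all data in the defocusing case and under the condition
$\norm{u_0}_{L^2}<\norm{Q}_{L^2(\R^2)}$ in the focusing case. Here $Q$ is the positive radial
solution of $\Delta Q-Q+Q^3=0$. Nowicki-Koth \cite{NK1} reached $s>\frac{11}{24}$ locally by
means of an almost sharp $L^4$-Strichartz estimate; see also \cite{BHWY} on this estimate.
In \cite{NK2} he extended the global theory to $s>\frac{36}{49}$ and proved, for
$s\in2\N$, the upper bound
\begin{equation}\label{upper}
\norm{u(t)}_{H^s}\lesssim_{u_0,\epsilon}(1+|t|)^{s-1+\epsilon}.
\end{equation}
These results leave open whether the higher Sobolev norms grow at all. For solutions
independent of $y$ the norms of integer order do not, because \eqref{CP} is then the
integrable modified Korteweg-de Vries equation.

The existence of unbounded Sobolev orbits is the usual mathematical formulation of an energy
cascade, and goes back to a question of Bourgain \cite{Bo} for the cubic Schr\"odinger
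equation. For that equation, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT}
obtained arbitrarily large finite growth on $\T^2$. Hani, Pausader, Tzvetkov and Visciglia
\cite{HPTV} found unbounded orbits on $\R\times\T^d$ for $2\leq d\leq4$, whereas their
modified scattering result gives no growth on $\RT$. Recent preprints of Chen
\cite{Ch1,Ch2} construct infinite cascades for the Schr\"odinger equation on $\T^2$ and for
the half-wave equation. Generic unboundedness is known for the integrable Szeg\H{o} equation
\cite{GG}. We are not aware of any earlier growth result for small solutions of \eqref{CP}.
Our first theorem provides growth in finite time.

\begin{theorem}\label{finite}
Let $s\geq\frac32$, $m\in\N$ and $\delta,K>0$. For either sign in \eqref{CP} there are
$u_0\in C_c^\infty(\RT)$ and $T>0$ such that the solution is global and
\[
\norm{u_0}_{H^s}+\norm{u_0}_{W^{m,4}}<\delta,\qquad\norm{u(T)}_{H^s}>K.
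\]
\end{theorem}

The mechanism differs from that of \cite{CKSTT,HPTV}. A wave of frequency $(\xi,q)$ moves
along the cylinder with speed $3\xi^2+q^2$. If four waves have the same speed and their
frequencies add up to zero, then these frequencies lie on an ellipse and cancel in pairs. So
the interactions which drive the cascade in \cite{HPTV} have no counterpart here. If the four
waves split into two pairs, with different speeds within each pair, the bilinear estimates
of \cite{MP,NK1} show that the interaction is weak. We use the remaining configuration, in
which exactly three waves have the same speed. Their interaction with a fourth wave can be
strong however small the masses are, provided the three waves form a thin packet.

This creates two problems. First, these quartets satisfy more equations than ordinary
resonances, and the transverse frequencies must be integers. We show in Section~\ref{s3} that
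the quartets containing a given fourth wave are parametrized by an elliptic curve, which has
positive rank for all but finitely many rational directions. This yields arbitrarily deep
trees of quartets. Second, the nonlinear phase rotation detunes the interaction long before
a substantial transfer has taken place. In Section~\ref{s4} we turn this rotation into a
control: over a long free flight, a tiny change of the modulus of a wave produces any
prescribed phase. A suitably phased wave then empties a long train of thin packets, one
after another.

Superposing the solutions of Theorem~\ref{finite} at large distances gives our main result.
Let $\Xc^s=H^s(\RT)$ in the defocusing case, and
$\Xc^s=\{u_0\in H^s(\RT):\norm{u_0}_{L^2}<\norm{Q}_{L^2(\R^2)}\}$ in the focusing case.

\begin{theorem}\label{main}
Let $s\geq\frac32$. The set of all $u_0\in\Xc^s$ for which the global, $H^1$-bounded solution
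of \eqref{CP} satisfies
\[
\limsup_{t\to+\infty}\norm{u(t)}_{H^s}=\limsup_{t\to-\infty}\norm{u(t)}_{H^s}=\infty
\]
is a dense $G_\delta$-subset of $\Xc^s$. The same holds with $\Xc^s$ replaced by the space of
smooth functions $\Xc^s\cap\bigcap_mW^{m,4}$ with its Fr\'echet topology.
\end{theorem}

Thus \eqref{upper} cannot be improved to a uniform bound, even for small data. Moreover,
generic small solutions do not scatter in $H^s$, with or without a phase correction. We
obtain no rate of growth, and the range $1<s<\frac32$ remains open.

Several ideas are borrowed. The choice of generic frequencies in $\Q(i)$, one generation at
a time, follows \cite{CKSTT}. Elliptic curves were used for resonant Rossby triads in
\cite{BH,Ko}. The way we propagate open sets in Section~\ref{s4} is that of Arnold's
transition chains \cite{Ar}. The justification of the envelope equations is standard weakly
nonlinear geometric optics, see \cite{JMR,KSM}. The passage from instability to generic
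unboundedness by Baire's theorem is due to Hani \cite{Ha}.

\section{Preliminaries}

\subsection{Notation}

We write $\iota\in\{1,-1\}$ for the sign in \eqref{CP}. For $\zeta=(\xi,q)$ we put
$\langle\zeta\rangle=(1+\xi^2+q^2)^{1/2}$ and
\begin{gather*}
\phi(\zeta)=\xi(\xi^2+q^2),\qquad v(\zeta)=3\xi^2+q^2,\\
R(\zeta,\zeta',\zeta'')=\phi(\zeta+\zeta'+\zeta'')-\phi(\zeta)-\phi(\zeta')-\phi(\zeta'').
\end{gather*}
A triple is \emph{resonant} if $R=0$, and \emph{trivial} if two of its entries add up to
zero. Trivial triples are resonant. In Section~\ref{s3} we identify $\zeta$ with
$z=\sqrt3\,\xi+iq\in\C$, so that
\begin{equation}\label{complex}
v=|z|^2,\qquad
3\sqrt3\,\phi=\Re z\,\big((\Re z)^2+3(\Im z)^2\big)=\tfrac12\Re\big(3|z|^2z-z^3\big).
\end{equation}

Given a depth $n\in\N$, let $\Ic$ be the set of words of length less than $n$ in the letters
$1,2$, including the empty word $\emptyset$. Let $\Lc$ be the set of such words of length
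$n$, and
\[
\Vc=\{\emptyset\}\cup\{w1,w2,w3:w\in\Ic\}.
\]
The \emph{quartet} of $w\in\Ic$ consists of the \emph{signal} $w$, the \emph{pumps} $w1,w2$
and the \emph{idler} $w3$. The \emph{descendants} of $w$ are its proper extensions in $\Vc$.

\subsection{Function spaces}

We use $\norm{f}_{H^s}=\norm{\langle D\rangle^sf}_{L^2(\RT)}$ and the usual spaces $W^{m,p}$.
By \cite[Theorem~1.3]{NK1}, \eqref{CP} is locally well-posed in $H^s$ for $s\geq1$, with a
lifespan controlled by the $H^1$-norm. Together with the $H^1$-bound of \cite{FM} recalled
above, this shows that data in $\Xc^s$ have global solutions in $C(\R,H^s)$, which depend
continuously on the data on compact time intervals. Data in $\Xc^s\cap\bigcap_jH^j$ give
solutions that are smooth in time with values in every $H^j$.

\begin{lemma}\label{stab}
Let $m\geq3$ be an integer and $M>0$. There is a constant $C_0$ with the following property.
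Let $U\in\bigcap_jC^1([0,T],H^j)$ be real-valued with $U(0)\in\Xc^1$, and suppose that
\begin{gather*}
\int_0^T\norm{U}_{W^{m+1,\infty}}^2\,\mathrm{d}t\leq M,\qquad
\int_0^T\norm{\partial_tU+\partial_x\Delta U-\iota\partial_x(U^3)}_{H^m}\,\mathrm{d}t\leq\beta,
\end{gather*}
where $\beta>0$ and $C_0^2T\beta^2\leq1$. Then the solution $u$ with $u(0)=U(0)$ satisfies
$\norm{u-U}_{H^m}\leq C_0\beta$ on $[0,T]$.
\end{lemma}

\begin{proof}
Let $F$ denote the error of $U$, and $r=u-U$. Then
\[
\partial_tr+\partial_x\Delta r=3\iota\big((U+r)^2\partial_xr+(2Ur+r^2)\partial_xU\big)-F.
\]
The operator $\partial_x\Delta$ is skew-adjoint and $H^m\subseteq W^{1,\infty}$. Integrating by
parts in the top order term, we get the usual energy inequality
\[
\tfrac{\mathrm{d}}{\mathrm{d}t}\norm{r}_{H^m}
\leq C\big(\norm{U}_{W^{m+1,\infty}}^2+\norm{r}_{H^m}^2\big)\norm{r}_{H^m}+C\norm{F}_{H^m}.
\]
Put $C_0=2Ce^{C(M+1)}$. As long as $\norm{r}_{H^m}\leq C_0\beta$, Gronwall's lemma gives
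$\norm{r}_{H^m}\leq\frac12C_0\beta$. The claim follows by continuity.
\end{proof}

\section{Trees of resonant quartets}\label{s3}

The goal of this section is the following set of frequencies.

\begin{prop}\label{tree}
Let $s\geq\frac32$ and $\delta>0$. There are a depth $n$ and distinct frequencies
$\zeta_\nu=(\xi_\nu,q_\nu)\in(0,\infty)\times\Z$, $\nu\in\Vc$, with the following properties,
where $v_\nu=v(\zeta_\nu)$.
\begin{enumerate}[label=(\roman*)]
\item For $w\in\Ic$ we have $\zeta_w+\zeta_{w3}=\zeta_{w1}+\zeta_{w2}$ and
$\phi(\zeta_w)+\phi(\zeta_{w3})=\phi(\zeta_{w1})+\phi(\zeta_{w2})$.
\item For $w\in\Ic$ we have $v_{w1}=v_{w2}=v_{w3}<v_w$.
\item Every nontrivial resonant triple in $\Lambda=\{\pm\zeta_\nu:\nu\in\Vc\}$ consists, up to
a common sign, of three distinct elements of $\{\zeta_{w1},\zeta_{w2},-\zeta_{w3},-\zeta_w\}$
for some $w\in\Ic$.
\item $\sum_{w\in\Lc}\xi_w\langle\zeta_w\rangle^{2s}
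\leq\delta\,\xi_\emptyset\langle\zeta_\emptyset\rangle^{2s}$.
\end{enumerate}
\end{prop}

We first decompose a single frequency. By homogeneity it suffices to consider
$z=1+i\alpha$. We call $\alpha$ the \emph{slope} of $z$ and always assume $\alpha>1$. Consider
the curve
\[
E_\alpha:\quad H^2=G_\alpha(\sigma)\coloneqq
3\sigma^4-6\alpha\sigma^3-3\sigma^2+4\alpha\sigma+\alpha^2+1.
\]
For a real point $(\sigma,H)\in E_\alpha$ with $3\sigma^2\neq1$ we put
\begin{equation}\label{param}
z_{1,2}=\frac{\sigma(\sigma+\alpha)\pm iH}{3\sigma^2-1}\,(1+i\sigma),\qquad z_3=z-z_1-z_2.
\end{equation}

\begin{lemma}\label{quartet}
The numbers \eqref{param} satisfy $|z_1|=|z_2|=|z_3|$ and $R(z_1,z_2,z_3)=0$.
\end{lemma}

\begin{proof}
Write $z_{1,2}=(p\pm ih)\omega$ with $p,h\in\R$ and $\omega=1+i\sigma$, so that
$z_3=z-2p\omega$. Clearly $|z_1|=|z_2|$. The equality $|z_1|=|z_3|$ reads
\[
h^2(1+\sigma^2)=3p^2(1+\sigma^2)-4p(1+\alpha\sigma)+1+\alpha^2.
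\]
After multiplication by $(3\sigma^2-1)^2$ this is the polynomial identity
\begin{align*}
(1+\sigma^2)G_\alpha(\sigma)={}&3\sigma^2(\sigma+\alpha)^2(1+\sigma^2)
-4\sigma(\sigma+\alpha)(1+\alpha\sigma)(3\sigma^2-1)\\
&+(1+\alpha^2)(3\sigma^2-1)^2.
\end{align*}
Let $d>0$ be the common value of the $|z_j|^2$. Then
$z_1z_2+z_2z_3+z_3z_1=z_1z_2z_3\bar z/d$, and hence
$z^3-\sum_jz_j^3=3z_1z_2z_3(|z|^2/d-1)$. By \eqref{complex},
\[
2\sqrt3\,R(z_1,z_2,z_3)=(|z|^2-d)\Re\Big(z-\frac{z_1z_2z_3}{d}\Big).
\]
The last factor vanishes, because $z_1z_2/d=\omega^2/|\omega|^2$ and
\[
\Re(z_3\omega^2)=1-\sigma^2-2\alpha\sigma-2p(1-3\sigma^2)=1+\sigma^2=|\omega|^2\Re z.\qedhere
\]
\end{proof}

\begin{lemma}\label{dense}
The curve $E_\alpha$ is irreducible for every $\alpha>1$. There is a finite set
$S\subseteq\Q$ with $2\notin S$ such that, for all rational $\alpha>1$ outside $S$, the rational
points of $E_\alpha$ are dense in its real points.
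\end{lemma}

\begin{proof}
We use the following classical fact, see \cite{AKM}. For a quartic
$G=A\sigma^4+B\sigma^3+C\sigma^2+D\sigma+E$ put
\[
I=12AE-3BD+C^2,\qquad J=72ACE+9BCD-27AD^2-27B^2E-2C^3.
\]
If the discriminant $\frac1{27}(4I^3-J^2)$ is nonzero, then the smooth projective model of
$H^2=G(\sigma)$ has genus one, and its Jacobian is $V^2=W^3-\frac I3W-\frac J{27}$.

In our case $I=108\alpha^2+45$ and $J=-972\alpha^4-2268\alpha^2-594$. The discriminant is
$-27(6\alpha^2-2)^3(6\alpha^2+2)<0$, so $E_\alpha$ is irreducible. With $W=U+3$ the Jacobian
becomes
\[
J_\alpha:\quad V^2=U^3+(3U-6\alpha^2+2)^2.
\]
For rational $\alpha$, the curve $E_\alpha$ has the rational point $(1,\alpha-1)$, so its smooth
model is isomorphic to $J_\alpha$ over $\Q$. Since the discriminant is negative, the group
$J_\alpha(\R)$ is a circle. It therefore suffices to find a rational point of infinite order.

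The point $P_\alpha=(\alpha^2-1,\alpha^3+3\alpha)$ lies on $J_\alpha$. For $\alpha=2$ it is the
point $(3,14)$ on $V^2=U^3+9U^2-132U+484$. The tangent there has slope $-\frac{51}{28}$, so
$2P_2$ is not integral. Rational torsion points on such a model are integral by the
Nagell-Lutz theorem \cite{ST}. Hence $P_2$ has infinite order. Consequently, for each
$k\geq1$ the algebraic condition $kP_\alpha=0$ holds for only finitely many $\alpha$. By
Mazur's theorem \cite{Ma}, a rational torsion point has order at most $12$. So we may take for
$S$ the set of rational $\alpha>1$ with $kP_\alpha=0$ for some $k\leq12$.
\end{proof}

Next we show that a generic decomposition creates no further resonances.

\begin{lemma}\label{generic}
Let $\Gamma=-\Gamma\subseteq\C$ be a finite set containing $z$. For all but finitely many real
points of $E_\alpha$ the following holds. The six numbers $\pm z_j$ are distinct and do not lie
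in $\Gamma$, and the slopes of $z_1,z_2$ do not lie in $S$. Every nontrivial resonant triple in
$\Gamma\cup\{\pm z_1,\pm z_2,\pm z_3\}$ with an entry outside $\Gamma$ consists, up to a common
sign, of three distinct elements of $\{z_1,z_2,z_3,-z\}$.
\end{lemma}

\begin{proof}
We have to avoid the zeros of finitely many rational functions on an irreducible curve. So
it suffices to show that none of them vanishes identically.

Put $e_0=i$ and $e_\pm=\frac12(\pm\sqrt3-i)$. Every permutation of $(e_0,e_+,e_-)$ is a limit of
$\lambda^{-1}(z_1,z_2,z_3)$ along real points of $E_\alpha$, with real $\lambda$ and
$|\lambda|\to\infty$. Indeed, for $\sigma\to\infty$, $H/\sigma^2\to\pm\sqrt3$ and
$\lambda=-\frac23\sigma$ the limit is $(e_\pm,e_\mp,e_0)$. For $\sigma\to\sigma_0=\pm1/\sqrt3$ we
have $G_\alpha(\sigma_0)=(\alpha+\sigma_0)^2$. With $H\to\alpha+\sigma_0$ and
$\lambda=\frac43(\alpha+\sigma_0)/(3\sigma^2-1)$ the limit is $(e_0,e_\pm,e_\mp)$. Finally,
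$H\mapsto-H$ exchanges $z_1$ and $z_2$.

This proves the assertions on distinctness and slopes. For the triples, let
$\{j,k,l\}=\{1,2,3\}$ and $o,o'\in\Gamma$. Up to order and a common sign, the nontrivial cases
are the following.
\begin{enumerate}[label=(\arabic*)]
\item $(z_j,o,o')$ with $o+o'\neq0$. Here $R$ is a polynomial of degree at most two in $z_j$.
Its quadratic part is given by the Hessian of $\phi$ at $o+o'$, which is not zero. A nonzero
quadratic form cannot vanish at all of $e_0,e_+,e_-$.
\item $(z_j,z_j,o)$ and $(z_j,z_j,z_j)$. If $z_j/\lambda\to e_+$, then $R/\lambda^3$ tends to
$6\phi(e_+)$ and $24\phi(e_+)$, respectively, and $\phi(e_+)=\frac14$.
\item $(z_j,-z_k,o)$. If $(z_j,z_k)/\lambda\to(e_+,e_-)$, then
$R/\lambda^3\to\phi(\sqrt3)-\frac12=\frac12$.
\item $(z_j,z_j,-z_k)$. If $(z_j,z_k)/\lambda\to(e_+,e_0)$, then
$R/\lambda^3\to\phi(\sqrt3-2i)-\frac12=\frac92$.
\item $(z_j,z_k,z')$ with $z'\in\Gamma\cup\{z_j,z_k,\pm z_l\}$. Lemma~\ref{quartet} gives
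$R(z_j,z_k,z')=R(z,-z_l,z')$. This is covered by (1), (2) or (3), unless $z'=-z$ or $z'=z_l$.
These two cases are the permitted ones.\qedhere
\end{enumerate}
\end{proof}

To obtain (iv) we stay close to decompositions with $z_1=z_2$. The function
\[
\psi(r)=\frac{1+3r^2}{4\sqrt r}
\]
decreases on $(0,\frac13)$, increases on $(\frac13,\infty)$, and $\psi(1)=1$. So for $\alpha>1$ the
equation $\psi(r)=\alpha$ has two roots $r_-<\frac13$ and $r_+>1$, both continuous in $\alpha$.
Let $r$ be one of them and $\sigma=(1+r)/(2\sqrt r)>1$. Then
$\sigma+\alpha=\sqrt r\,(3\sigma^2-1)$, and the identity
\[
G_\alpha(\sigma)=(\alpha+2\sigma-3\sigma^3)^2-(\sigma^2-1)(3\sigma^2-1)^2
\]
shows that $(\sigma,0)\in E_\alpha$. At this \emph{degenerate point},
\begin{equation}\label{deg}
z_1=z_2=\tfrac{1+r}2(1+i\sigma),\qquad\Re(-z_3)=r>0,\qquad|z|^2-|z_1|^2=2|z-z_1|^2>0.
\end{equation}
The last equality is the parallelogram law for $z=z_1+(z-z_1)$ and $-z_3=z_1-(z-z_1)$.
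Extending $z\mapsto z_1$ by homogeneity, we obtain two continuous maps $\Psi_\pm$ of the sector
$\Sigma=\{0<\Re z<\Im z\}$ into itself. Under $\Psi_\pm$, with $r=r_\pm$, the real part, the
imaginary part and the slope are multiplied by
\begin{equation}\label{factors}
\frac{1+r}2,\qquad\frac{(1+r)^2}{1+3r^2},\qquad\frac{2(1+r)}{1+3r^2}.
\end{equation}

\begin{lemma}\label{chain}
Let $\hat z_0=1+2i$. Let $\hat z_{j+1}=\Psi_-(\hat z_j)$ if the slope of $\hat z_j$ is less than
$\frac{23}2$, and $\hat z_{j+1}=\Psi_+(\hat z_j)$ otherwise. Then for every $s\geq\frac32$,
\[
\inf_{n\geq1}\;2^n\Re\hat z_n\,(\Im\hat z_n)^{2s}=0.
\]
\end{lemma}

\begin{proof}
By \eqref{factors}, each step multiplies $\mu_j=2^j\Re\hat z_j(\Im\hat z_j)^3$ by
\[
\kappa(r)=\frac{(1+r)^7}{(1+3r^2)^3}.
\]
Suppose that the current slope $\alpha$ lies in $[\frac{10}7,\frac{23}2)$, as it does initially.
Since $\psi(\frac1{25})<\frac{10}7$, we have $r_-<\frac1{25}$, and so
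\[
r_-=\frac{(1+3r_-^2)^2}{16\alpha^2}\leq\frac{1.01}{16\alpha^2}<0.031.
\]
Hence $\Psi_-$ multiplies the slope by a factor in $[2,2.062]$. After finitely many such steps
the slope lies in $[11.5,23.72]$. The values of $r$ in these steps add up to at most
$\frac43\cdot0.031$, so together they multiply $\mu_j$ by at most $e^{0.29}<1.34$.

The next step uses $\Psi_+$. Since $\psi(6)<11.2$ and $\psi(10)>23.79$, we have $6<r_+<10$. The
derivative $\kappa'(r)$ has the sign of $3r^2-18r+7$, which is positive there. So
$\kappa(r_+)\leq11^7/301^3<0.72$. The new slope lies between $7/(2\sqrt6)>\frac{10}7$ and
$11/(2\sqrt{10})$, and the cycle starts again.

Each cycle multiplies $\mu_j$ by at most $1.34\cdot0.72<0.97$, which proves the claim for
$s=\frac32$. Since $2^j\Re\hat z_j$ increases, we also have $\Im\hat z_j\leq\Im\hat z_0$ at the end
of each cycle. The claim for $s>\frac32$ follows.
\end{proof}

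\begin{proof}[Proof of Proposition \ref{tree}]
Let $\delta'>0$. By Lemma~\ref{chain} there are $n$ and an open neighbourhood
$O_n\subseteq\Sigma$ of $\hat z_n$ such that
\[
2^n\Re z\,(\Im z)^{2s}\leq\delta'\Re\hat z_0\,(\Im\hat z_0)^{2s}\qquad\text{for }z\in O_n.
\]
Going backwards, choose open neighbourhoods $O_j\subseteq\Sigma$ of $\hat z_j$ such that the map
$\Psi_\pm$ used at step $j$ sends $O_j$ into $O_{j+1}$.

Put $z_\emptyset=1+2i$. There is no nontrivial resonant triple in $\{\pm z_\emptyset\}$. We treat
the words $w\in\Ic$ one at a time, in order of length. Suppose that $w$ has length $j$, that
$z_w\in\Q(i)\cap O_j$, and that its slope $\alpha$ is not in $S$. Choose a rational point of
$E_\alpha$ near the degenerate point that corresponds to step $j$, and put
\[
(z_{w1},z_{w2},z_{w3})=\Re z_w\cdot(z_1,z_2,-z_3)\in\Q(i)^3.
\]
By \eqref{deg} and continuity, $z_{w1},z_{w2}\in O_{j+1}$, $\Re z_{w3}>0$ and $|z_{w1}|<|z_w|$.
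Lemma~\ref{dense} provides infinitely many such points. We may therefore avoid the exceptions
in Lemma~\ref{generic}, applied to the set $\Gamma$ of all numbers $\pm z_\nu/\Re z_w$ chosen so
far. This continues the induction and, with Lemma~\ref{quartet}, gives (i), (ii) and (iii).

Finally, we multiply all $z_\nu$ by a common denominator. This preserves (i), (ii), (iii) and
gives $q_\nu\in\Z$. For $\nu\in\Ic\cup\Lc$ we have $z_\nu\in\Sigma$, hence
$q_\nu^2\leq\langle\zeta_\nu\rangle^2\leq3q_\nu^2$. Since $\Lc$ has $2^n$ elements, (iv) holds with
$\delta=3^s\delta'$.
\end{proof}

\section{Control of the envelope system}\label{s4}

Fix frequencies as in Proposition~\ref{tree}. We will see in Section~\ref{s5} that wave packets
with these carrier frequencies have envelopes $\sqrt{\xi_\nu}\,a_\nu(\tau,X)$ governed by
\begin{equation}\label{env}
(\partial_\tau-v_\nu\partial_X)a_\nu=i\Omega_\nu a_\nu+i\frac{\partial\Hc}{\partial\bar a_\nu},
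\qquad\nu\in\Vc,
\end{equation}
where
\begin{gather*}
\Omega_\nu=\iota\xi_\nu\Big(6\sum_{\nu'\in\Vc}\xi_{\nu'}|a_{\nu'}|^2-3\xi_\nu|a_\nu|^2\Big),\\
\Hc=\sum_{w\in\Ic}2g_w\Re\big(a_{w1}a_{w2}\bar a_{w3}\bar a_w\big),\qquad
g_w=6\iota\sqrt{\xi_w\xi_{w1}\xi_{w2}\xi_{w3}}.
\end{gather*}
A \emph{state} is a family $B=(B_\nu)_{\nu\in\Vc}$ of bounded Borel functions $\R\to\C$ with
compact support. A \emph{solution} is a family of Borel functions, bounded on bounded time
intervals, that satisfies the integrated form of \eqref{env} along every characteristic. We do
not identify functions that agree almost everywhere. Thus $\norm{\cdot}_\infty$ is a true
supremum, while $\norm{\cdot}_2$ is the norm of $L^2(\R)$. The aim of this section is the
following.

\begin{prop}\label{transfer}
Let $\mu>0$ and $0<\kappa_0<1$. There are a solution $a$ of \eqref{env} with data in
$C_c^\infty(\R)$ and a time $\tau_0>0$ such that $\norm{a_\emptyset(\tau_0)}_2^2>\mu$ and
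\[
\norm{a_\nu(0)}_2^2\leq3\mu\quad(\nu\in\Lc),\qquad
\norm{a_\nu(0)}_2^2\leq\kappa_0\mu\quad(\nu\in\Vc\setminus\Lc).
\]
\end{prop}

We begin with the Cauchy theory and with the tool that controls phases.

\begin{lemma}\label{cauchy}
For each state $B$ there is a unique global solution with $a(0)=B$. It propagates with speed
at most $\max v_\nu$, and it is smooth if $B$ is. For fixed $\tau$, the map $B\mapsto a(\tau)$ is
Lipschitz continuous in $L^2$ on every set of uniformly bounded states.
\end{lemma}

\begin{proof}
Local existence, uniqueness and finite speed follow from Picard iteration in the supremum
norm. For $w\in\Ic$ put $M_w^2=|a_{w1}|^2+|a_{w2}|^2+2|a_{w3}|^2$, and put $M_w=0$ for $w\in\Lc$.
The three waves in $M_w$ have the same speed, the $\Omega_\nu$ are real, and the contributions
of the quartet of $w$ cancel. Hence
\[
|(\partial_\tau-v_{w1}\partial_X)M_w^2|\leq CM_w(M_{w1}^3+M_{w2}^3),\qquad
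\big|(\partial_\tau-v_\emptyset\partial_X)|a_\emptyset|\big|\leq CM_\emptyset^3.
\]
By induction from $\Lc$ towards $\emptyset$, this bounds $\norm{a(\tau)}_\infty$ in terms of
$|\tau|$ and $\norm{B}_\infty$. Global existence follows. Gronwall's lemma then gives the
persistence of regularity and the $L^2$-estimate for differences.
\end{proof}

Let $\Bc$ be the Banach space of bounded Borel functions on an interval $[0,L]$, with the
supremum norm. We use the convention $\arg0=0$.

\begin{lemma}\label{twist}
Let $\Theta,\chi\in\Bc$ be real-valued. The map $\Wc b=b\,e^{i(\Theta|b|^2+\chi)}$ is a
homeomorphism of $\Bc$. If $\inf|\Theta|\geq2\pi/\delta^2$ and $b,b'\in\Bc$ satisfy $|b|=|b'|$,
then there is $\tilde b\in\Bc$ with
$\norm{\tilde b-b}_\infty\leq\delta$ and $\norm{\Wc\tilde b-b'}_\infty\leq\delta$.
\end{lemma}

\begin{proof}
The inverse of $\Wc$ has the same form as $\Wc$. At each point let $e\in[0,2\pi/|\Theta|)$ be the
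unique number with $\arg b+\Theta(|b|^2+e)+\chi\equiv\arg b'\pmod{2\pi}$. Then
$\tilde b=(|b|^2+e)^{1/2}e^{i\arg b}$ has the required properties.
\end{proof}

All waves move to the left, and signals are faster than their pumps. We call a state $B$
\emph{incoming} if, for every $w\in\Ic$, we have $B_{w3}=0$ and every point of
$\supp B_{w1}\cup\supp B_{w2}$ lies strictly to the left of every point of $\supp B_w$. The next
proposition says that any signal can be produced from its pumps and a small seed.

\begin{prop}\label{stage}
Let $B$ be an incoming state and $0<\kappa<1$. Let $w\in\Ic$ be such that $\norm{B_w}_2>0$ and
$B_\nu=0$ for all descendants $\nu$ of $w$. For all sufficiently small $\eta>0$ there are a
solution $a^\eta$ and a time $T_\eta>0$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item On every bounded interval, $a^\eta(0)$ remains uniformly bounded and converges to $B$ in
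$L^2$ as $\eta\to0$.
\item The state $B'=a^\eta(-T_\eta)$ is incoming, and
\[
\norm{B'_w}_2^2\leq\kappa\norm{B_w}_2^2,\qquad
0<\norm{B'_{wj}}_2^2\leq(1+2\kappa)\norm{B_w}_2^2\quad(j=1,2).
\]
For all other $\nu$, the function $|B'_\nu|$ is a translate of $|B_\nu|$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Reduction to four waves.} Put $c=v_w-v_{w1}>0$ and $g=g_w$. After a translation,
the convex hull of $\supp B_w$ is $[0,cL]$ with $L>0$. In the coordinates
\[
Y=\frac{X+v_w\tau}c,\qquad Z=-\frac{X+v_{w1}\tau}c,\qquad Y+Z=\tau,
\]
we have $\partial_\tau-v_w\partial_X=\partial_Z$ and $\partial_\tau-v_{w1}\partial_X=\partial_Y$. We call
the modes outside the quartet of $w$ \emph{passive} and put
\[
\rho=\sum_{\nu\text{ passive}}\xi_\nu|B_\nu(X+v_\nu\tau)|^2.
\]
Since $X+v_\nu\tau=cY+(v_\nu-v_w)\tau$, there is $Z_*>0$ such that $\rho$ equals a function
$\rho_0(Y)$ for $0\leq Y\leq L$ and $Z\leq-Z_*$. For $b=a_w$ and $f_j=a_{wj}$ we consider
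\begin{equation}\label{four}
\begin{aligned}
\partial_Zb&=i\omega_0b+igf_1f_2\bar f_3,&\qquad\partial_Yf_1&=i\omega_1f_1+igbf_3\bar f_2,\\
\partial_Yf_3&=i\omega_3f_3+ig\bar bf_1f_2,&\partial_Yf_2&=i\omega_2f_2+igbf_3\bar f_1.
\end{aligned}
\end{equation}
Here $\omega_0,\dots,\omega_3$ are $\Omega_w,\Omega_{w1},\Omega_{w2},\Omega_{w3}$ with the passive part
of the sum replaced by $\rho$. Where $f=0$ we have
\[
\omega_0=\gamma|b|^2+6\iota\xi_w\rho,\qquad\gamma=3\iota\xi_w^2\neq0.
\]
Solutions of \eqref{four} satisfy
\begin{equation}\label{MR}
\partial_Z|b|^2=\partial_Y|f_3|^2=-\partial_Y|f_1|^2=-\partial_Y|f_2|^2
=2\Re\big(ig\bar bf_1f_2\bar f_3\big).
\end{equation}

We solve \eqref{four} for $Y\geq0$, $Z\geq Z_0$ with the data
\[
b(Y,Z_0)=b_0(Y)\mathbf 1_{[0,L]}(Y),\qquad f(0,Z)=f_*\mathbf 1_E(Z),\qquad
f_*=\big(\sqrt N,\sqrt{(1+\kappa)N},0\big).
\]
The seed $b_0\in\Bc$, the number $N>0$ and the finite union of compact intervals
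$E\subseteq(Z_0,0)$ will be chosen below. By \eqref{MR}, $|f_j|^2\leq2N\mathbf 1_E(Z)$, and then
$b$ is bounded as well. With these a priori bounds, Picard iteration gives a unique solution.
Its value at $(Y,Z)$ depends only on the data at smaller $Y$ and $Z$. We extend it to the plane
by $b=f_3=0$ for $Y<0$ and $f=0$ for $Z<Z_0$. In these regions the remaining components only
rotate their phases along their characteristics.

For passive $\nu$ we define $a_\nu$ by $(\partial_\tau-v_\nu\partial_X)a_\nu=i\Omega_\nu a_\nu$ and
$a_\nu(0)=B_\nu$. This is explicit, because $|a_\nu(\tau,X)|=|B_\nu(X+v_\nu\tau)|$. We claim that
the resulting family solves \eqref{env} for $\tau\leq0$. Let $w'\in\Ic$, $w'\neq w$. Its idler
vanishes, so the only cubic term of its quartet that remains is $a_{w'1}a_{w'2}\bar a_{w'}$. If
$w'\in\{w1,w2\}$, both pumps of $w'$ vanish. Otherwise $w'$ and at least one of its pumps are
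passive. Their supports are disjoint for $\tau\leq0$, since $B$ is incoming and
$v_{w'}>v_{w'1}$. This proves the claim.

Take any $T_\eta>|Z_0|$. At time $-T_\eta$ we have $f_3=0$, the pumps are supported in $Y<0$, and
$|b|=|b_0|\mathbf 1_{[0,L]}$. In particular, $b$ is supported in the backward transport of the
convex hull of $\supp B_w$. Therefore $B'=a(-T_\eta)$ is incoming, and
\begin{equation}\label{norms}
\norm{B'_w}_2^2=c\int_0^L|b_0|^2\,\mathrm{d}Y,\qquad
\norm{B'_{w1}}_2^2=cN|E|,\qquad\norm{B'_{w2}}_2^2=(1+\kappa)cN|E|.
\end{equation}

\emph{Step 2: Tuning the signal.} Let $0<\eta<1$. On $[0,L]$ we put
\begin{gather*}
b^*(Y)=B_w(cY),\qquad F=\min\big\{|b^*|^2+\eta,\;Y(L-Y)/\eta\big\},\\
F_*=\int_0^LF\,\mathrm{d}Y,\qquad h(Y)=\frac1{F_*}\int_0^YF\,\mathrm{d}Y'.
\end{gather*}
As $\eta\to0$, $F\to|b^*|^2$ boundedly on $(0,L)$, so $cF_*\to\norm{B_w}_2^2$. Near the endpoints
$F=Y(L-Y)/\eta$. Hence $0<h<1$ and $F\leq C_\eta\sqrt{h(1-h)}$ on $(0,L)$. Put
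\[
I_1=N(1-h),\qquad I_2=N(1+\kappa-h),\qquad I_3=Nh,\qquad P=\sqrt{I_1I_2I_3}.
\]
Since $P\geq N^{3/2}\sqrt{\kappa h(1-h)}$, we can fix $N$ so large that
$NF/F_*\leq|g|\eta P$ on $[0,L]$.

For $b\in\Bc$ let $f^0(Y)$ solve the three equations for $f$ in \eqref{four}, with $\rho=\rho_0$,
with this given $b$, and with $f^0(0)=f_*$. We claim that for every $\beta\in\Bc$ with
$\beta\geq\eta/2$ there is $b\in\Bc$ such that, everywhere on $[0,L]$,
\begin{equation}\label{tuned}
|b|=\beta,\qquad|f^0_j|^2=I_j,\qquad2\Re\big(ig\bar bf^0_1f^0_2\bar f^0_3\big)=NF/F_*.
\end{equation}
We call such a $b$ \emph{tuned}. To construct it, define $\vartheta$ on $(0,L)$ by
$2g\beta P\sin\vartheta=NF/F_*$ and $|\vartheta|\leq\frac\pi2$. This is possible by the choice of
$N$. The $\omega_j$ are determined by the prescribed moduli. Let $\vartheta_j$ be a primitive of the
locally bounded function $\omega_j+g\beta P\cos\vartheta/I_j$ on $(0,L)$. For $j=1,2$ this function
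is bounded near $0$, and we normalize $\vartheta_j(0)=0$. Put
\[
f^0_j=\sqrt{I_j}\,e^{i\vartheta_j},\qquad b=\beta e^{i(\vartheta_1+\vartheta_2-\vartheta_3+\vartheta)}
\]
on $(0,L)$, and $b=\beta$ at the endpoints. Then
$\bar bf^0_1f^0_2\bar f^0_3=\beta Pe^{-i\vartheta}$. Multiplying the equation for $f_j$ by $\bar f_j$
and taking real and imaginary parts, we see that $f^0$ is a solution on $(0,L)$. Its derivative
is bounded, so it extends continuously to $[0,L]$, with $f^0(0)=f_*$. This proves the claim.
Note that $f^0_1(L)=0$.

\emph{Step 3: One thin packet.} Let $M^2=\norm{b^*}_\infty^2+4$, and let $\Bc_M$ be the open ball of
radius $M$ in $\Bc$. For $b\in\Bc_M$ and $0<\ell<1$, solve \eqref{four} on $[0,L]\times[0,\ell]$
with $\rho=\rho_0$, $b(\cdot,0)=b$ and $f(0,\cdot)=f_*$. Put $\Cc b=b(\cdot,\ell)$. In this step the
constants may depend on $\eta$ and $N$, but not on $\ell$ or $b$.

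The solution is bounded by a constant, so $|b(Y,Z)-b(Y,0)|\leq C\ell$. Gronwall's lemma in $Y$
gives $|f(Y,Z)-f^0(Y)|\leq C\ell$. In the same way, the differences $\delta b,\delta f$ of two such
solutions satisfy
\[
\sup|\delta f|\leq C\sup|\delta b|,\qquad
\sup|\delta b(Y,Z)-\delta b(Y,0)|\leq C\ell\sup|\delta b|.
\]
Thus, for small $\ell$, the map $\Cc-\mathrm{Id}$ has Lipschitz constant at most $\frac12$. So
$\Cc$ is continuous and open on $\Bc_M$. Moreover, $f_1(L,\cdot)$ depends continuously on $b$ in
the supremum norm. If $b\in\Bc_M$ is tuned, then \eqref{MR} and \eqref{tuned} give
\begin{equation}\label{kick}
\big\lVert|\Cc b|^2-|b|^2-\ell NF/F_*\big\rVert_\infty<C_1\ell^2,\qquad
\norm{f_1(L,\cdot)}_\infty<C_1\ell.
\end{equation}
We now take $\ell=F_*/(Nk)$, where the integer $k$ is so large that the above applies and
\begin{equation}\label{klarge}
(k+1)C_1\ell^2\leq\eta^2/2,\qquad2|g|F_*C_1\ell\leq\eta.
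\end{equation}

\emph{Step 4: A train of packets.} The set $E$ will consist of $k$ intervals of length $\ell$, all
in the region $Z\leq-Z_*$. The $j$-th interval is preceded by a gap of length $T_j>0$, and the
first gap starts at $Z_0$. On the strip $0\leq Y\leq L$, an interval acts on the signal by $\Cc$,
and a gap of length $T$ acts by
\[
\Wc_Tb=b\exp\big(iT(\gamma|b|^2+6\iota\xi_w\rho_0)\big).
\]
We choose $T_1,\dots,T_k$ and nonempty open sets $O_0,\dots,O_k\subseteq\Bc$ inductively, so that
\begin{equation}\label{Oj}
\big\lVert|b|^2-\eta^2-jF/k\big\rVert_\infty<(j+1)C_1\ell^2\qquad\text{for }b\in O_j,
\end{equation}
and so that every $b\in O_j$ is the signal after the $j$-th packet for some seed $b_0\in O_0$,
with $|f_1(L,\cdot)|<C_1\ell$ on all $j$ packets. By \eqref{klarge}, condition \eqref{Oj} implies
$|b|\geq\eta/2$ and $b\in\Bc_M$.

Let $O_0$ be the set defined by \eqref{Oj} with $j=0$. Given $O_j$ with $j<k$, pick $b\in O_j$ and
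a tuned $b'$ with $|b'|=|b|$. By \eqref{kick} and continuity, $b'$ has an open neighbourhood
$O'\subseteq\Bc_M$ such that, for all signals in $O'$, the output satisfies \eqref{Oj} with $j+1$
in place of $j$ and $\norm{f_1(L,\cdot)}_\infty<C_1\ell$. By Lemma~\ref{twist}, the open set
$\Wc_{T_{j+1}}(O_j)\cap O'$ is nonempty if $T_{j+1}$ is large enough. Its image under $\Cc$ is open,
and we take it as $O_{j+1}$.

It remains to fix the final phase. Pick $b\in O_k$. By \eqref{Oj} and \eqref{klarge},
$\big||b|-\sqrt F\big|\leq2\eta$. We place the whole train so that the last packet ends at $Z=-T$,
where $T\geq Z_*+L+1/\eta$. This fixes $Z_0$. It does not affect the construction above, because
$\rho_0$ does not depend on $Z$. The time $\tau=0$ corresponds to $Z=-Y$. So the flight from the
last packet to this time acts as in Lemma~\ref{twist}, with $\Theta=\gamma(T-Y)$ and some real
$\chi\in\Bc$. For large $T$ there is therefore an element of $O_k$ that arrives within distance
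$\eta$ of $|b|e^{i\arg b^*}$. Let $b_0\in O_0$ be a corresponding seed, and $a^\eta$ the solution
from Step~1. Then
\begin{equation}\label{window}
\big|a^\eta_w(0,cY)-\sqrt{F(Y)}\,e^{i\arg b^*(Y)}\big|\leq3\eta\qquad\text{for }0\leq Y\leq L.
\end{equation}

\emph{Step 5: Conclusion.} The packets keep radiating after the signal has passed, and we have
to bound this radiation. For $Y>L$ we have $b(Y,Z_0)=0$. Integrating \eqref{MR} in $Z$, we see
that $\int_E|f_1(Y,Z)|^2\,\mathrm{d}Z$ is nonincreasing for $Y\geq L$. It is therefore at most
$C_1^2\ell^2|E|$. Since $N|E|=Nk\ell=F_*$, the Cauchy-Schwarz inequality and \eqref{klarge} give
\[
|b(Y,Z)|\leq|g|\int_E|f_1f_2f_3|\,\mathrm{d}Z'\leq2|g|N\,C_1\ell\,|E|\leq\eta
\qquad\text{for }Y>L.
\]
So at time $0$ the signal vanishes for $X<0$, satisfies \eqref{window} on $[0,cL]$, and is at most
$\eta$ for $X>cL$. The three waves $f_j$ are supported in $X\geq cT\geq c/\eta$, and the passive
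modes equal $B_\nu$. This proves (a). Finally, $|b_0|^2\leq2\eta^2$ and
$cN|E|=cF_*\to\norm{B_w}_2^2$. Hence (b) follows from \eqref{norms} for small $\eta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{transfer}]
Call a state \emph{productive} if the solution starting from it satisfies
$\norm{a_\emptyset(\tau)}_2^2>\mu$ for some $\tau\geq0$. Suppose that $B$ is productive, and that
states $B^\eta$ converge to $B$ as in Proposition~\ref{stage}(a). Then $B^\eta$ is productive for
small $\eta$. Indeed, by finite speed of propagation only a fixed bounded interval matters, and
we can apply the $L^2$-continuity in Lemma~\ref{cauchy} to the states restricted to it.

Choose $\kappa>0$ with $2(1+2\kappa)^n\leq3$ and $3\kappa\leq\kappa_0$. Start from a state with
$\norm{B_\emptyset}_2^2=2\mu$ whose other components vanish. It is incoming and productive. Apply
Proposition~\ref{stage} to the words $w\in\Ic$ one at a time, in order of length. Each time take
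$\eta$ so small that $a^\eta(0)$ is productive, and replace $B$ by $B'=a^\eta(-T_\eta)$. The new state
is incoming and productive, and it satisfies the hypotheses for the next word.

By (b), the final state satisfies the two norm bounds of the proposition. Mollification preserves
these bounds and, for a small mollification parameter, also productivity. The time $\tau_0$ is
positive because $\kappa_0<1$.
\end{proof}

\section{Growth of Sobolev norms for mZK}\label{s5}

\subsection{Growth in finite time}

\begin{proof}[Proof of Theorem \ref{finite}]
We may assume that $\delta<\norm{Q}_{L^2(\R^2)}$, $m\geq3$ and $m\geq s$. Take the frequencies of
Proposition~\ref{tree}, with $\delta_0=\delta^2/(20K^2)$ in place of $\delta$. Put
\[
W_\nu=4\pi\xi_\nu\langle\zeta_\nu\rangle^{2s},\qquad\mu=K^2/W_\emptyset,
\]
and choose $\kappa_0\in(0,1)$ with $\kappa_0\sum_\nu W_\nu\leq\delta_0W_\emptyset$. The solution $a$ from
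Proposition~\ref{transfer} is smooth, has compact support on $[0,\tau_0]\times\R$, and satisfies
\begin{equation}\label{weights}
\sum_\nu W_\nu\norm{a_\nu(0)}_2^2\leq4\delta_0K^2=\frac{\delta^2}5,\qquad
\sum_\nu W_\nu\norm{a_\nu(\tau_0)}_2^2>K^2.
\end{equation}

Put $A_{\zeta_\nu}=\sqrt{\xi_\nu}\,a_\nu$ and $A_{-\zeta_\nu}=\overline{A_{\zeta_\nu}}$. For
$\zeta=(\xi,q)\in\Lambda$ let $\theta_\zeta=\xi x+qy+\phi(\zeta)t$. We define the real-valued function
\[
U^\epsilon=\epsilon\sum_{\zeta\in\Lambda}A_\zeta e^{i\theta_\zeta}
-\iota\epsilon^3\sum_{\substack{\zeta,\zeta',\zeta''\in\Lambda\\R(\zeta,\zeta',\zeta'')\neq0}}
\frac{\xi+\xi'+\xi''}{R(\zeta,\zeta',\zeta'')}\,
A_\zeta A_{\zeta'}A_{\zeta''}\,e^{i(\theta_\zeta+\theta_{\zeta'}+\theta_{\zeta''})},
\]
where all amplitudes are evaluated at $(\tau,X)=(\epsilon^2t,\epsilon^2x)$, and
$0\leq t\leq T=\tau_0/\epsilon^2$.

We expand the error $\partial_tU^\epsilon+\partial_x\Delta U^\epsilon-\iota\partial_x((U^\epsilon)^3)$ in
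powers of $\epsilon$. Only odd powers occur, and the terms of order $\epsilon$ vanish. At order
$\epsilon^3$ the first sum contributes $(\partial_\tau-v(\zeta)\partial_X)A_\zeta\,e^{i\theta_\zeta}$. The
second sum cancels the nonresonant cubic terms, because $\partial_t+\partial_x\Delta$ multiplies
$e^{i(\theta_\zeta+\theta_{\zeta'}+\theta_{\zeta''})}$ by $-iR$.

By Proposition~\ref{tree}(i) and (iii), every resonant triple has its sum in $\Lambda$. Among the
triples with sum $\zeta_\nu$, the trivial ones contribute
$\big(6\sum_{\nu'}|A_{\zeta_{\nu'}}|^2-3|A_{\zeta_\nu}|^2\big)A_{\zeta_\nu}$ to the cube. Each quartet
containing $\nu$ contributes six orderings of one further triple. After multiplication by
$i\iota\xi_\nu$, these terms add up to $\sqrt{\xi_\nu}$ times the right-hand side of \eqref{env}. So
the terms of order $\epsilon^3$ vanish as well.

The error is therefore a finite sum of terms $\epsilon^jG(\epsilon^2t,\epsilon^2x)e^{i\theta}$ with
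$j\geq5$, where $G$ is smooth with compact support and $\theta$ is a fixed linear phase. Its
$H^m$-norm is $O(\epsilon^4)$. Also $\norm{U^\epsilon}_{W^{m+1,\infty}}=O(\epsilon)$.

Since the elements of $\Lambda$ are distinct, Plancherel's theorem gives, for $\tau\in\{0,\tau_0\}$,
\[
\lim_{\epsilon\to0}\norm{U^\epsilon(\tau/\epsilon^2)}_{H^s}^2=\sum_\nu W_\nu\norm{a_\nu(\tau)}_2^2.
\]
Moreover, $\norm{U^\epsilon(0)}_{W^{m,4}}=O(\epsilon^{1/2})$. By \eqref{weights}, for small $\epsilon$ the
function $u_0=U^\epsilon(0)\in C_c^\infty$ satisfies the required smallness condition. In particular
it lies in $\Xc^s$.

Lemma~\ref{stab} applies with $M=O(1)$ and $\beta=O(\epsilon^2)$, since $T\beta^2=O(\epsilon^2)$. It
gives $\norm{u(T)-U^\epsilon(T)}_{H^s}=O(\epsilon^2)$. By \eqref{weights}, $\norm{u(T)}_{H^s}>K$ for
small $\epsilon$.
\end{proof}

\subsection{Generic unboundedness}

\begin{proof}[Proof of Theorem \ref{main}]
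Let $\Xc$ be either of the two spaces in the statement. It is an open subset of a Fr\'echet space,
hence a Baire space, and $C_c^\infty\cap\Xc$ is dense in it. By continuous dependence, the sets
\[
G_K^\pm=\Big\{u_0\in\Xc:\sup_{\pm t\geq0}\norm{u(t)}_{H^s}>K\Big\},\qquad K\in\N,
\]
are open. Since $u\in C(\R,H^s)$, their intersection is exactly the set in the theorem. By the
symmetry $u(t,x,y)\mapsto u(-t,-x,y)$ it suffices to show that each $G_K^+$ is dense.

Let $\tilde u_0\in C_c^\infty\cap\Xc$, with solution $\tilde u$. Let $m\geq\max\{3,s\}$ be an integer,
and let $\delta>0$ be so small that the $H^s$-ball of radius $\delta$ around $\tilde u_0$ lies in
$\Xc^s$. Take $u$ and $T$ from Theorem~\ref{finite}, and put
\[
u_\lambda(t,x,y)=u(t,x-\lambda,y),\qquad U_\lambda=\tilde u+u_\lambda.
\]
Then $U_\lambda$ solves the equation up to the error
$-3\iota\partial_x(\tilde u^2u_\lambda+\tilde uu_\lambda^2)$. The orbits $\tilde u([0,T])$ and $u([0,T])$
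are compact in the algebra $H^{m+1}$, so they can be approximated uniformly by functions with
support in a fixed compact set. Hence the error tends to zero in $C([0,T],H^m)$ as
$\lambda\to\infty$, while $U_\lambda$ stays bounded in $W^{m+1,\infty}$.

By Lemma~\ref{stab}, the solution $u^{(\lambda)}$ with data $U_\lambda(0)$ satisfies
\[
\lim_{\lambda\to\infty}\norm{u^{(\lambda)}(T)}_{H^s}^2
=\lim_{\lambda\to\infty}\norm{U_\lambda(T)}_{H^s}^2
=\norm{\tilde u(T)}_{H^s}^2+\norm{u(T)}_{H^s}^2>K^2.
\]
So $U_\lambda(0)\in G_K^+$ for large $\lambda$. This function is within distance $\delta$ of $\tilde u_0$
in both $H^s$ and $W^{m,4}$. Since $\delta$ can be arbitrarily small and $m$ arbitrarily large,
$G_K^+$ is dense.
\end{proof}

\begin{rem}
The restriction $s\geq\frac32$ enters only through Lemma~\ref{chain}, and we do not claim that it is
optimal. It reflects the energy that is left behind in the idlers. The proof also uses
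translations to spatial infinity and a large common denominator of the frequencies. It therefore
does not decide whether the growth occurs for Schwartz data.
\end{rem}

\end{document}
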